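\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{dfn}[thrm]{Definition}
\newtheorem{rmrk}[thrm]{Remark}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\OO{\mathcal{O}}
\def\PP{\mathcal{P}}
\def\frg{\mathfrak{g}}
\def\frh{\mathfrak{h}}
\def\SL{{\rm SL}(2,\mathbb{C})}
\def\Xt{\widetilde{X}}

\begin{document}

\begin{abstract}
We uniformize the compact complex threefolds with numerically flat tangent bundle, with no K\"ahler or homogeneity assumption. Up to a finite cover, they are the quotients of $\C^3$ by groups of triangular automorphisms with unitary diagonal, and certain twisted quotients of $\SL$. As an application, a compact complex threefold is a nilmanifold with invariant complex structure if and only if its tangent bundle is nef, its canonical bundle is trivial and its fundamental group is nilpotent. We also prove a converse of Salamon's structure theorem in every dimension.
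\end{abstract}

\title[Numerically flat threefolds and nilmanifolds]{Numerically flat complex threefolds\\ and a characterization of nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

\noindent A \emph{complex nilmanifold} is a compact quotient $\Gamma\backslash G$ of a simply connected nilpotent Lie group by a lattice, with a complex structure that is left-invariant on $G$. These manifolds have trivial canonical bundle, and they carry many of the known explicit solutions of the heterotic supersymmetry equations. In six real dimensions Salamon \cite{S} found the groups that occur. Ugarte and Villacampa \cite{UV} classified the non-nilpotent complex structures and solved the Strominger system on the balanced ones. In such results invariance is a hypothesis. Our aim is to deduce it from the complex geometry of the manifold.

The relevant property is a form of flatness. Following \cite{DPS}, a holomorphic vector bundle $E$ is \emph{numerically flat} if $E$ and $\det E^*$ are nef. The tangent bundle of a complex nilmanifold is numerically flat. A compact K\"ahler manifold with numerically flat tangent bundle is finitely covered by a torus, and the only other compact complex surfaces with this property are the Kodaira surfaces \cite{DPS}. In higher dimension, Wang \cite{W} and Boothby \cite{Bo} described the manifolds whose tangent bundle is trivial or Hermitian flat. Their theorems do not cover the non-nilpotent structures, whose tangent bundles are non-split extensions.

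In Theorem~\ref{main} we treat all compact complex threefolds. We show that $T_X$ is numerically flat if and only if a finite unramified cover of $X$ is of one of two kinds:
\begin{enumerate}
\item[(a)] a quotient of $\C^3$ by a polycyclic group of automorphisms
$$(z_1,z_2,z_3)\mapsto(\chi_1z_1+f_1,\ \chi_2z_2+f_2(z_1),\ \chi_3z_3+f_3(z_1,z_2)),\qquad |\chi_j|=1;$$
\item[(b)] a quotient of $\SL$ by a cocompact lattice acting by $g\mapsto\gamma g\rho(\gamma)^{-1}$, where $\rho$ is unitary or is triangular with unitary diagonal.
\end{enumerate}
The manifolds in (b) belong to the families of Ghys \cite{G1}. We deduce that the three-dimensional complex nilmanifolds are exactly the compact threefolds with numerically flat tangent bundle and nilpotent fundamental group (Theorem~\ref{nil3}). So the classifications in \cite{S,UV} account for every complex structure with nef tangent bundle and trivial canonical bundle on the manifolds they concern. We do not enumerate the non-nilpotent groups in (a), and we leave the uniformization problem open in dimension at least four.

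Related rigidity theorems in dimension three start from a holomorphic Riemannian metric \cite{DZ}, a holomorphic Anosov flow \cite{G2}, a meromorphic frame \cite{CLLPT} or a meromorphic function \cite{COP}. None of these is given here, and neither is a holomorphic connection or a finite-dimensional local model. We have only the filtration of $T_X$ provided by Cao, Deng and Matsumura \cite{CDM}. In the main case we construct smooth flows along a foliation and show that they are conformal at large scale on a subfoliation. A volume estimate then gives their exact growth rate. From this we build a transverse projective structure and, in the end, the group $\SL$.

Section~\ref{flags} is valid in every dimension. It shows that the flag of foliations found by Salamon characterizes complex nilmanifolds among compact complex manifolds with nilpotent fundamental group. In Section~\ref{reduction} we prove that a finite cover of a numerically flat threefold has either such a flag or a foliation defined by a nowhere closed 1-form. Section~\ref{nonclosed} deals with the second possibility, and Section~\ref{classif} contains the classification and its consequences.

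\section{Salamon flags and complex nilmanifolds}\label{flags}

\noindent From now on $X$ is a compact connected complex manifold, $\Xt$ is its universal cover and $\Gamma=\pi_1(X)$. A bundle is \emph{Hermitian flat} if it comes from a unitary representation of $\Gamma$. Forms with values in such a bundle are differentiated with its flat connection.

\begin{dfn}
{\rm A \emph{Salamon flag} on an $n$-dimensional manifold $X$ is a sequence of holomorphic foliations $T_X=F_0\supset F_1\supset\cdots\supset F_n=0$ in which $F_k$ has codimension $k$ and is the kernel of a closed, nowhere vanishing, holomorphic $k$-form $\Theta_k$ with values in a Hermitian flat line bundle.}
\end{dfn}

By \cite{S}, a complex nilmanifold has an invariant $(1,0)$-coframe with $d\omega^j$ in the ideal generated by $\omega^1,\ldots,\omega^{j-1}$. The forms $\Theta_k=\omega^1\wedge\cdots\wedge\omega^k$ are then closed and define a Salamon flag.

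Take local coordinates in which $F_k$ is given by $dz_1=\cdots=dz_k=0$. In a parallel unit frame, $\Theta_k$ is $dz_1\wedge\cdots\wedge dz_k$ times a function of $z_1,\ldots,z_k$. Replacing the coordinates one after another by primitives, we can make all these functions equal to 1. Two such charts are related by
\begin{equation}\label{tri}
z_k'=\chi_kz_k+f_k(z_1,\ldots,z_{k-1}),\qquad k=1,\ldots,n,
\end{equation}
with constants $|\chi_k|=1$. We call an automorphism of $\C^n$ of this form \emph{triangular}.

\begin{prop}\label{unif}
$X$ has a Salamon flag if and only if it is a quotient of $\C^n$ by a group of triangular automorphisms. In this case $\Gamma$ is polycyclic.
\end{prop}

\begin{proof}
One implication is clear. For the other, lift the atlas to $\Xt$, where we may take all $\chi_k=1$. Fix a Hermitian metric on $X$, and let $Z_k$ be the section of $F_{k-1}$ on $\Xt$ that is orthogonal to $F_k$ and has $dz_k(Z_k)=1$. The real fields $cZ_k+\bar c\bar Z_k$, $c\in\C$, are bounded, hence complete.

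We prove by induction that the first $k$ coordinates can be chosen globally, and that they define a surjection $D_k\colon\Xt\to\C^k$ with connected, simply connected fibres. The case $k=0$ is trivial. The restriction of $dz_{k+1}$ to the fibres of $D_k$ is well defined and closed. Over a small ball $B\subset\C^k$, integrate it along the fibres from a holomorphic section. This gives a function on $D_k^{-1}(B)$ which locally differs from $z_{k+1}$ by a holomorphic function of $D_k$. The differences of these functions form a cocycle on $\C^k$. Since $H^1(\C^k,\OO)=0$, we obtain a global $z_{k+1}$.

The flows of $Z_{k+1}$ identify each fibre of $D_k$ with the product of $\C$ and any fibre of $D_{k+1}$ inside it. This completes the induction. The map $D_n$ is a biholomorphism, and the deck transformations have the form \eqref{tri}. Finally, $\Gamma$ is a solvable Poincar\'e duality group, so it is polycyclic \cite{Bi}.
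\end{proof}

The $f_k$ are so far arbitrary entire functions. For nilpotent $\Gamma$ we shall replace them by polynomials. Write $\OO_k=\OO(\C^k)$ and $\PP_k=\C[z_1,\ldots,z_k]$. We call an action of a simply connected nilpotent real Lie group $G$ on $\C^k$ \emph{unipotent} if it has the form \eqref{tri} with all $\chi_j=1$, and with $f_j$ polynomial in $z$ and in the exponential coordinates of $G$. Then $\PP_k$ is a union of finite-dimensional unipotent $G$-modules.

The comparison of polynomial and entire cocycles is due to Hasegawa, Sillari and Tomassini \cite{HST} when $\Gamma\backslash\C^k$ is a nilmanifold. We need it for actions that are not proper, and we use a different argument.

\begin{lemma}\label{poly}
Suppose that $G$ acts unipotently and transitively on $\C^k$. Let $\Gamma\subset G$ be a lattice and $\chi$ a unitary character of $\Gamma$. Then $H^q(\Gamma,\PP_k\otimes\chi)\to H^q(\Gamma,\OO_k\otimes\chi)$ is an isomorphism for all $q$.
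\end{lemma}

\begin{proof}
We use induction on $k$. The operator $\partial=\partial/\partial z_k$ commutes with $G$. We first show that it is nilpotent on $\mathcal{H}=H^q(\Gamma,\OO_k\otimes\chi)$.

Let $o(g)=g\cdot0$, and let $\frh\subset\frg_\C$ be the inverse image of $T^{0,1}\C^k$ under $do$. The map $o$ is a trivial smooth bundle with Euclidean fibres. By the Dolbeault and Poincar\'e lemmas, $C^\infty(G)\otimes\bigwedge^\bullet\frh^*$ is a resolution of $\OO_k$. Its terms are $\Gamma$-acyclic, so $\mathcal{H}$ is the cohomology of the corresponding $\chi$-twisted complex on $\Gamma\backslash G$. This complex is elliptic because $\frh+\bar\frh=\frg_\C$. Hence $\mathcal{H}$ is finite-dimensional, and the infimum of the $L^2$ norms of representatives is a norm on it.

Given $c\in\C$, choose $\xi\in\frg$ whose vector field equals $ce_k$ at $0$. This field is independent of $z_k$, so $o(g\exp t\xi)=o(g)+tce_k$ for real $t$. Right translation by $\exp t\xi$ therefore acts on the complex and induces $\exp(tc\partial)$ on $\mathcal{H}$. It preserves Haar measure and ${\rm ad}\,\xi$ is nilpotent, so its $L^2$ norm grows at most polynomially in $t$. Thus every eigenvalue $\lambda$ of $\partial$ satisfies ${\rm Re}(c\lambda)=0$ for all $c$, and so it is zero.

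Now consider the exact sequences
$$0\longrightarrow\OO_{k-1}[z_k]_{\deg<m}\longrightarrow\OO_k\xrightarrow{\ \partial^m\ }\OO_k\longrightarrow0.$$
They form a direct system whose transition map on the last term is $\partial$. The cohomology of $\Gamma$ commutes with direct limits, so the inclusion $\OO_{k-1}[z_k]\subset\OO_k$ induces isomorphisms in twisted cohomology. So does $\PP_k\subset\OO_{k-1}[z_k]$, by the filtration by degree in $z_k$, the induction hypothesis and the five lemma.
\end{proof}

The next result is a holomorphic counterpart of the theorem of \cite{FGH} on affine manifolds with nilpotent holonomy and parallel volume.

\begin{thrm}\label{converse}
A compact complex manifold of any dimension is biholomorphic to a complex nilmanifold if and only if it has a Salamon flag and nilpotent fundamental group.
\end{thrm}

\begin{proof}
It remains to prove sufficiency. Write $X=\Gamma\backslash\C^n$ as in Proposition~\ref{unif}. The group $\Gamma$ is torsion-free, and it is a lattice in its Malcev completion $G$, which has dimension $2n$. We show by induction that, after a triangular change of coordinates, the action of $\Gamma$ on $\C^k$ extends to a transitive unipotent action of $G$.

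The action on the next coordinate is $z_{k+1}\circ\gamma=\chi(\gamma)z_{k+1}+f_\gamma$, with $f_\gamma\in\OO_k$. Adding an element of $\OO_k$ to $z_{k+1}$ changes the cocycle by a coboundary. By Lemma~\ref{poly} and finite generation, we may assume that all $f_\gamma$ lie in a finite-dimensional $G$-module $W\subset\PP_k$.

A finitely generated nilpotent group has no cohomology with coefficients in a non-trivial character. If $\chi\neq1$, we may therefore take $f_\gamma=0$. Then $|z_{k+1}|$ is an unbounded continuous function on $X$, which is impossible. So $\chi=1$, and $\Gamma$ acts unipotently on $W\oplus\C z_{k+1}$. By Malcev's theorem this representation extends uniquely to a polynomial representation of $G$. This gives a unipotent action on $\C^{k+1}$.

The stabilizer of $0\in\C^k$ is connected, and it acts on the fibre over $0$ by a real vector space of translations. Suppose that a non-zero real linear form $\lambda$ vanishes on this space. Then $g\cdot(0,w)\mapsto\lambda(w)$ is a well defined, smooth, unbounded, $G$-invariant function on $\C^{k+1}$, again a contradiction. Hence the action is transitive.

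For $k=n$ the orbit map $G\to\C^n$ is a diffeomorphism, and the complex structure it induces on $G$ is left-invariant.
\end{proof}

\section{Numerically flat tangent bundles in dimension three}\label{reduction}

\noindent On any compact complex manifold, a bundle is numerically flat if and only if it has a filtration by holomorphic subbundles with Hermitian flat quotients. The filtration was constructed in \cite{DPS} in the K\"ahler case and in \cite[Theorem~5.3]{CDM} in general. The converse follows from \cite[Proposition~1.15]{DPS}. In particular, a manifold with a Salamon flag has numerically flat tangent bundle. We recall three standard facts.

\begin{lemma}\label{basic}
Let $L$ be a Hermitian flat line bundle on a compact $n$-fold.
\begin{enumerate}
\item[(i)] Holomorphic sections of Hermitian flat bundles are parallel.
\item[(ii)] If $E$ is numerically flat, a non-zero holomorphic map $E\to L$ is surjective at every point, and its kernel is numerically flat.
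\item[(iii)] Every holomorphic $L$-valued $(n-1)$-form is closed.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) the squared norm of the section is plurisubharmonic, hence constant, and the vanishing of its complex Hessian says that the section is parallel. In (ii), take a filtration with irreducible Hermitian flat quotients, and let $E_j$ be the first term on which the map is non-zero. By (i), $E_j/E_{j-1}\to L$ is an isomorphism, and the kernel is filtered by the other quotients. For (iii), apply Stokes' theorem to $d\beta\wedge d\bar\beta$.
\end{proof}

\begin{dfn}
{\rm A \emph{distal Ghys quotient} is a compact quotient of $\SL$ by an action $g\mapsto\gamma g\rho(\gamma)^{-1}$ of a torsion-free cocompact lattice $\Gamma\subset\SL$, where the homomorphism $\rho$ takes values in ${\rm SU}(2)$ or in the group of upper triangular matrices of $\SL$ with diagonal entries of modulus one.}
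\end{dfn}

The tangent bundle of such a quotient is the flat bundle of ${\rm Ad}\circ\rho$, so it is numerically flat.

\begin{prop}\label{trich}
Let $X$ be a compact threefold with numerically flat tangent bundle. After passing to a finite unramified cover, one of the following holds:
\begin{enumerate}
\item[(i)] $X$ has a Salamon flag;
\item[(ii)] $X$ is a distal Ghys quotient;
\item[(iii)] there is a nowhere vanishing holomorphic $1$-form $\theta$, with values in a Hermitian flat line bundle, such that $\theta\wedge d\theta=0$, $d\theta$ vanishes nowhere, and the line bundle $\ker d\theta$ is Hermitian flat.
\end{enumerate}
\end{prop}

\begin{proof}
Let $K$ be the closure of the monodromy on the graded bundle of a filtration of $T_X$. We pass to a cover on which $K$ is connected, and refine the filtration so that its quotients are irreducible.

\smallskip
\emph{Case 1: $T_X$ is Hermitian flat.} We argue as in \cite{Bo}. The torsion is holomorphic, hence parallel. So the parallel fields on $\Xt$ are complete and span a complex Lie algebra $\frg$. Thus $\Xt$ is the group $G$ of $\frg$, and $\Gamma$ is discrete in $G\rtimes K$.

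Suppose that $K$ is not abelian. Then $\Gamma$ is not virtually solvable. Discrete subgroups of connected amenable Lie groups are virtually solvable \cite{Mi}, so $G=\SL$. Hence $\Gamma$ is a cocompact lattice in $(\SL\times{\rm SU}(2))/\pm1$. A torsion-free subgroup of finite index in its inverse image projects isomorphically onto a cocompact lattice of $\SL$, which gives (ii).

If $K$ is a torus, Borel's fixed point theorem gives a $K$-invariant two-dimensional subalgebra of $\frg$. It defines an integrable parallel subbundle $F$, to which we return in Case~4.

\smallskip
\emph{Case 2: there is an irreducible Hermitian flat subbundle $V$ of rank two.} Then $K$ acts on $V$ through a group containing ${\rm SU}(2)$. Let $\theta\colon T_X\to T_X/V$ be the projection. If $d\theta|_V\neq0$, it is parallel. Then $T_X=V\oplus\ker d\theta$ is Hermitian flat, and Case~1 applies.

Otherwise $d\theta=\eta\wedge\theta$ with $\eta\in H^0(V^*)=0$, so $\theta$ is closed. The bracket of parallel sections is a parallel map $\bigwedge^2V\to V$, so it is zero. As in Proposition~\ref{unif}, a primitive $\Xt\to\C$ of $\theta$ has connected, simply connected fibres. These are therefore Euclidean spaces $\C^2$. The second derived subgroup of $\Gamma$ fixes the primitive and acts properly by isometries on a fibre, so it is virtually abelian. This is impossible, because its linear part is dense in ${\rm SU}(2)$.

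\smallskip
\emph{Case 3: there is an irreducible Hermitian flat quotient $\theta\colon T_X\to V$ of rank two, with Hermitian flat kernel $L$.} Contraction with $d\theta$ is a parallel map $L\to{\rm End}\,V$. Its image is scalar, because the trace-free part of ${\rm End}\,V$ is irreducible. Its trace is zero, because the $\det V$-valued 2-form $\theta\wedge\theta$ is closed by Lemma~\ref{basic}(iii). So $d\theta$ descends to a parallel map $\bigwedge^2V\to V$, and it vanishes.

Thus $L$ is a transversely Euclidean foliation. The closure $H\subset\C^2\rtimes{\rm U}(2)$ of its holonomy acts cocompactly on $\C^2$. The leaves are complete flat surfaces, and so are their lifts to the Lie foliation on the transverse unitary frame bundle. By Carri\`ere's theorem \cite{Ca}, a Riemannian foliation of a compact manifold whose leaves have polynomial growth has nilpotent structural Lie algebra. Here this means that the Lie algebra of $H$ is nilpotent.

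The linear part of this algebra is normalized by ${\rm SU}(2)$, so it is scalar. Its translations form an ${\rm SU}(2)$-invariant real subspace, which is $\C^2$ or $0$. If it is $\C^2$, then $H/\C^2$ is a closed virtually abelian subgroup of ${\rm U}(2)$. If it is $0$, then either $H$ is discrete and has finite linear part, or its identity component is a circle of scalar rotations whose centre is fixed by $H$. Each possibility contradicts either irreducibility or cocompactness. So this case does not occur.

\smallskip
\emph{Case 4: there is a flag $L\subset F\subset T_X$ whose quotients are Hermitian flat line bundles.} We may assume that $F$ is integrable. Indeed, let $\theta\colon T_X\to T_X/F$ be the projection. If $d\theta|_F\neq0$, then $T_X=F\oplus R$, where $R=\ker d\theta\cong T_X/F$. The bracket of parallel sections gives a holomorphic map $R\otimes L\to F$. If its image lies in $L$, we replace $F$ by $L\oplus R$. If not, it splits $F$. Then $T_X$ is a sum of Hermitian flat line bundles, and we take $F$ from Case~1.

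Now $d\theta=\eta\wedge\theta$ with $\eta\in H^0(F^*)$. If $\eta\neq0$, Lemma~\ref{basic}(ii) gives (iii). If $\eta=0$, the three forms $\theta$, $\bigwedge^2T_X\to\det(T_X/L)$ and $\bigwedge^3T_X\to\det T_X$ are closed, the second by Lemma~\ref{basic}(iii). This gives (i).
\end{proof}

\section{Foliations defined by a nowhere closed form}\label{nonclosed}

\noindent In this section $X$ and $\theta$ are as in Proposition~\ref{trich}(iii). Put $F=\ker\theta$ and $L=\ker d\theta\subset F$. There are charts $(x,s,y)$ in which $\theta=e^sdx$, in a parallel unit frame, and $\partial_y$ is a parallel unit section of $L$. They are related by
\begin{equation}\label{charts}
x'=h(x),\qquad e^{s'}h'(x)=\nu e^s,\qquad y'=\chi y+f(x,s),
\end{equation}
with constants $|\nu|=|\chi|=1$. The leaves of $F$ are given locally by $x={\rm const}$. The leaves of $L$ are complete flat surfaces. For $w\in L_p$ we write $p+w$ for the endpoint of the corresponding segment. We identify fibres of Hermitian flat bundles by parallel transport. All estimates are uniform in $p$, and $o(|w|)$ refers to $|w|\to\infty$.

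\subsection{Large scale geometry of the leaves}

Let $\mathcal{S}$ be the sheaf of sections $f(x,s)\partial_y$ of $L$. It is the kernel of the surjection $\OO(L)\to\OO$ given by differentiation along $L$. Hence $H^1(X,\mathcal{S})$ is finite-dimensional.

The operator $\partial_s$ acts on $\mathcal{S}$ independently of the chart. The class of the cocycle $f$ in \eqref{charts} is therefore killed by $Q(\partial_s)$, for some non-constant polynomial $Q$. Since $Q(\partial_s)$ is surjective on germs, the class comes from its kernel. So we may choose the coordinates $y$ in such a way that every $f(x,\cdot)$ lies in the finite-dimensional space of entire functions
$$E=\ker Q(d/dz)\subset\OO(\C).$$
This space is invariant under the shifts $(S_\tau\delta)(z)=\delta(z+\tau)$. We fix a norm on it.

The family of curves $\{x={\rm const},\ y=\sigma(s)\}$, $\sigma\in E$, is now independent of the chart. The germs of such curves through the points of $X$ form an affine bundle. Choose a smooth section $p\mapsto\sigma_p$. For $w\in L_p$, continue a chart along the segment from $p$ to $p+w$ and define $\Delta(p,w)\in E\otimes L_p$ by
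$$\Delta(p,w)(z)=(\sigma_{p+w}-\sigma_p)(s(p)+z).$$
This is additive under concatenation of segments. By compactness,
\begin{equation}\label{lip}
\Delta(p,w)(0)=w,\qquad\|\Delta(p,w)\|\leq C|w|.
\end{equation}

The tangents to the curves $\sigma_p$ give a global smooth $(1,0)$-field $\xi=\partial_s+g\,\partial_y$, where $g(p)=\sigma_p'(s(p))$. For $\tau\in\C$, let $\Phi_\tau$ be the time one map of $\tau\xi+\bar\tau\bar\xi$. It preserves the foliation $L$, and it acts on the local leaf spaces of $L$ by $s\mapsto s+\tau$. It lifts to diffeomorphisms $w\mapsto w_\tau$ from $L_p$ to $L_{\Phi_\tau p}$, fixing $0$, such that $\Phi_\tau(p+w)=\Phi_\tau p+w_\tau$. For $\tau$ in a bounded set,
\begin{equation}\label{shift}
\Delta(\Phi_\tau p,w_\tau)=S_\tau\Delta(p,w)+O(1)
\end{equation}
uniformly in $w$. To see this, pass to the universal cover of the leaf of $F$. There $s$, $y$ and the $E$-valued map $\sigma$ are globally defined. The error in \eqref{shift} is the difference of the increments of $\sigma$, recentred at $s(p)+\tau$, along two trajectories of bounded length.

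Let $\mu=|d\theta\wedge dy|^2$, and let $A_\tau(p,r)$ be the area of $\{w_\tau:|w|\leq r\}$. Then
\begin{equation}\label{area}
\int_XA_\tau(p,r)\,d\mu(p)=\pi r^2\,|e^{-\tau}|^2\,\mu(X).
\end{equation}
Indeed, $\Phi_\tau^*\mu=|e^\tau|^2J\mu$, where $J$ is the Jacobian along $L$. So the mean of $J$ is $|e^{-\tau}|^2$. Averaging over discs in $L$ does not change this mean, because translations along $L$ define a volume preserving action of $\C$ on the unit circle bundle of $L$.

\begin{lemma}\label{conformal}
$\Delta(p,w)=we^{-z}+o(|w|)$. In particular, $w_\tau=e^{-\tau}w+o(|w|)$ uniformly for bounded~$\tau$.
\end{lemma}

\begin{proof}
Let $\delta\in E$ be a limit of $\Delta(p_j,w_j)/w_j$ with $|w_j|\to\infty$. Then $\delta(0)=1$. Applying \eqref{lip} to the left-hand side of \eqref{shift}, we get $\|S_\tau\delta\|\leq C|\delta(\tau)|$ for every $\tau\in\C$. So $\delta$ has no zeros and $\delta'/\delta$ is bounded. Hence $\delta=e^{\lambda z}$.

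Only finitely many exponentials lie in $E$, and the subsets $\{|w|\geq R\}$ of the total space of $L$ are connected. So $\lambda$ is the same for all sequences. It follows that $w_\tau=e^{\lambda\tau}w+o(|w|)$, and that $A_\tau(p,r)/\pi r^2$ tends uniformly to $|e^{\lambda\tau}|^2$. Comparing with \eqref{area} for all $\tau$ gives $\lambda=-1$.
\end{proof}

Consider the flow $\varphi_t=\Phi_{-t}$, and write $w(t)=w_{-t}$ for $t\geq0$. Lemma~\ref{conformal} determines the growth of $w(t)$ only up to a subexponential factor. We need to remove this factor.

\begin{lemma}\label{growth}
The limit $P(p,w)=\lim_{t\to\infty}e^{-t}w(t)$ exists and is continuous. Moreover,
$$P(p,w)=w+o(|w|),\qquad|w(t)|\leq Ce^t(1+|w|).$$
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection of $E$, commuting with shifts, onto the generalized eigenspace $\{e^{-z}q(z):\deg q\leq m\}$. On this space $\|S_\tau\|\leq C|e^{-\tau}|(1+|\tau|)^m$. Put $\Delta_t=\Delta(\varphi_tp,w(t))$. Summing the errors in \eqref{shift} over unit intervals, we see that $S_t\Pi\Delta_t$ converges uniformly in $(p,w)$. Its limit is $e^{-z}q(z)$, where the polynomial $q=q_{p,w}$ depends continuously on $(p,w)$. The same summation gives
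\begin{equation}\label{shadow}
\Pi\Delta_t=S_{-t}(e^{-z}q)+O(1).
\end{equation}
Evaluating at $z=0$ and using Lemma~\ref{conformal}, we obtain
\begin{equation}\label{eval}
e^tq(-t)=w(t)+o(|w(t)|)+O(1).
\end{equation}
All the assertions follow from \eqref{eval}, with $P=q$, once we know that $q$ is constant.

We first claim that there is $R$ such that
\begin{equation}\label{lower}
|w(t)|\geq e^t\qquad\mbox{for all }|w|\geq R\mbox{ and }t\geq0.
\end{equation}
Let $\tau=-t+it'$ with $|t'|\leq t$. Let $(p',w')$ be the image of $(p,w)$ under $\varphi_t$ followed by $\Phi_{it'}$. Divide this motion into at most $2t+2$ steps of length at most one. For sufficiently long vectors, Lemma~\ref{conformal} shows that a step $\tau_0$ multiplies the length by at least $e^{-1/8}|e^{-\tau_0}|$. So, if $R$ is large and $|w|\geq R$, the vectors keep length at least $R/2$, and $|w'|\geq\frac12Re^{t/2}$. On the other hand, \eqref{shift} and \eqref{shadow} give
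$$\bigl(\Pi\Delta(p',w')\bigr)(0)=e^{-\tau}q(\tau)+O\bigl((1+t)^{m+1}\bigr).$$
The left-hand side has modulus at least $|w'|/2$. For large $R$ it follows that $q(\tau)\neq0$.

Thus every root $\alpha$ of $q$ lies outside the sector $|t'|\leq t$, and so $|1+t/\alpha|\geq1/\sqrt2$ for $t\geq0$. Hence $|q(-t)|\geq2^{-m/2}|q(0)|$. Since $q(0)=w+o(|w|)$, formula \eqref{eval} gives \eqref{lower} after increasing $R$.

By \eqref{lower}, the image under $\varphi_t$ of any disc of radius $R$ in $L_p$ contains the open disc of radius $e^t$ about the image of its centre. Suppose that some $q_{p,w}$ is not constant, and choose one of maximal degree. By continuity and \eqref{eval}, there are a non-empty open set $U$ and constants $r,c,t_0>0$ such that each $p\in U$ has a vector with $|w|\leq r$ and $|w(t)|\geq cte^t$ for $t\geq t_0$. The image of the segment $[0,w]$ is then a curve of diameter at least $cte^t$. Its $e^t$-neighbourhood lies in the image of the disc of radius $r+R$. So $A_{-t}(p,r+R)\geq cte^{2t}$ on $U$, which contradicts \eqref{area}.
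\end{proof}

\subsection{Transverse affine and projective structures}

For $d=1,2$, a \emph{$d$-connection} is a collection of functions $u$ on the charts \eqref{charts} such that
$$u'\,h'(x)^d=u+c_d(h),$$
where $u'$ is the function in the second chart, $c_1(h)=h''/h'$, and $c_2(h)$ is the Schwarzian derivative. Smooth $d$-connections exist, by a partition of unity. A $d$-connection that is a holomorphic function of $x$ alone is equivalent to a transverse affine structure on $F$ if $d=1$, and to a transverse projective structure if $d=2$.

Fix a smooth $d$-connection $u$. For a path from $p$ to $p'$ in a leaf of $F$, continue the coordinate $x$ along the path, and call $e^{-ds(p)}(u(p')-u(p))$ the \emph{increment} of $u$. Up to a unit factor determined by the frame at $p$, it depends only on the homotopy class of the path in the leaf. It is bounded on paths of bounded length, and it is $O(|w|)$ on the segment from $p$ to $p+w$. For $d=1$ we denote the increment on this segment by $a(p,w)$.

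Along an orbit of $\varphi$, the time interval $[t,t+1]$ contributes $O(e^{-dt})$ to the increment. Hence $u_\infty(p)=\lim_{t\to\infty}u(\varphi_tp)$, with $x$ continued along the orbit, is a continuous $d$-connection. This is the usual linearization along a contracted direction; compare \cite{G2}.

The holonomy of $F$ from $p$ to $\varphi_tp$ has derivative $O(e^{-t})$ in a fixed finite atlas, by \eqref{charts}. By compactness there are $t_0$ and $\varepsilon>0$ such that, for $t=t_0$, it is defined on the transverse disc of radius $\varepsilon$ about any $p$ and has derivative at most $1/2$ there. So the holonomy $h_j$ at time $jt_0$ satisfies
\begin{equation}\label{contract}
|h_j'|\leq2^{-j}\qquad\mbox{on the disc of radius }\varepsilon.
\end{equation}

\begin{lemma}\label{transverse}
The foliation $F$ is transversely projective. If $a(p,w)=o(|w|)$, it is transversely affine.
\end{lemma}

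\begin{proof}
Take $d=2$ for the first statement and $d=1$ for the second. In both cases the increment of $u$ on a segment of length $O(e^t)$ is $o(e^{dt})$. The increment of $u_\infty$ on a path is the limit of $e^{-dt}$ times the increment of $u$ on its image under $\varphi_t$. By Lemma~\ref{growth}, $u_\infty$ is therefore constant along $L$.

Next consider the path from $p$ to $\Phi_\tau p$, with $|\tau|\leq1$. The maps $\varphi_1\Phi_\tau$ and $\Phi_\tau\varphi_1$ differ by a bounded translation along $L$. It follows that $\varphi_n\Phi_\tau p=\Phi_\tau\varphi_np+v_n$, where $v_n$ is a sum of images of bounded vectors under $\varphi_0,\ldots,\varphi_{n-1}$. By Lemma~\ref{growth}, $|v_n|=O(e^n)$. So the increment of $u_\infty$ on this path vanishes too, and $u_\infty$ is a continuous function of $x$ alone.

On the disc in \eqref{contract} we now have $u_\infty=(u_\infty\circ h_j)(h_j')^d-c_d(h_j)$, where the $u_\infty$ on the right is read in the final chart. The first term tends uniformly to zero. Hence $u_\infty$ is a uniform limit of holomorphic functions.
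\end{proof}

From now on $u$ is a smooth 1-connection.

\begin{lemma}\label{slope}
$a(p,w)=\kappa(p)w+o(|w|)$, where $\kappa$ is a continuous section of a Hermitian flat line bundle and $|\kappa|$ is constant.
\end{lemma}

\begin{proof}
The form $ds+u\,dx$ is globally defined. So there is a smooth $(1,0)$-field $\zeta$, defined on $X$ up to locally constant unit factors, which annihilates this form and has $\theta(\zeta)=1$. In a chart, $\zeta=e^{-s}\partial_x-b\,\partial_s+k\,\partial_y$, where $b=e^{-s}u$. For a real parallel unit field $W$ tangent to $L$,
$$[W,\zeta]=-(Wb)\,\xi+(Wk+g\,Wb)\,\partial_y.$$
This bracket is bounded, by compactness. Thus, in a chart continued over the whole plane $L_p$, the 1-form $\beta=dk+g\,db$ on that plane is uniformly bounded, and $d\beta=dg\wedge db$. Also,
$$b(p+w)-b(p)=a(p,w),\qquad g(p+w)-g(p)=\Delta(p,w)'(0)=-w+o(|w|).$$

Take any points $p_j$ and any $r_j\to\infty$. The maps $a_j(w)=a(p_j,r_jw)/r_j$ are uniformly Lipschitz, so a subsequence converges locally uniformly to a map $a_*$. The corresponding rescalings $g_j$ of $g-g(p_j)$ converge locally uniformly to $-w$. Hence $dg_j\wedge da_j=d(g_j\,da_j)$ tends to $-dw\wedge da_*$ as a current. This form is also $r_j^{-1}$ times the differential of a uniformly bounded form, so $dw\wedge da_*=0$. Therefore $a_*$ is holomorphic. As it is Lipschitz and vanishes at $0$, it is complex linear.

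Apply this to $p_j=\varphi_jp$ and $r_j=e^j$. By Lemma~\ref{growth}, the increment of $u_\infty$ from $p$ to $p+w$ is
$$\lim_{j\to\infty}e^{-j}a(\varphi_jp,w(j))=\kappa(p)P(p,w),$$
with $\kappa(p)$ independent of $w$. Since $P\neq0$ for large $w$, the section $\kappa$ is continuous. The increments of $u$ and $u_\infty$ on segments differ by $O(1)$, which gives the stated expansion.

By additivity, $|\kappa|$ is constant along $L$. We also have $a(\Phi_\tau p,w_\tau)=e^{-\tau}a(p,w)+O(1)$, so $|\kappa|$ is $\Phi_\tau$-invariant by Lemma~\ref{conformal}. It is thus constant on the leaves of $F$. By \eqref{contract} and uniform continuity, it is constant on transverse discs as well.
\end{proof}

\subsection{The global structure}

We shall use the following vanishing theorem. If $\Gamma\subset\SL$ is a torsion-free cocompact lattice and $\chi$ is a unitary character, then
\begin{equation}\label{rag}
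H^1(\Gamma,{\rm Sym}^k\C^2\otimes\chi)=0\qquad\mbox{for }k\geq1.
\end{equation}
For trivial $\chi$ this is Raghunathan's theorem \cite{Ra}. Its proof, given in detail in \cite[Section~2]{MP}, writes the Laplacian on 1-forms as the sum of a non-negative Laplacian and a pointwise positive definite operator. This identity is local, so it is unchanged by a unitary flat twist.

\begin{prop}\label{global}
If $\kappa=0$, then $X$ has a Salamon flag. If $\kappa\neq0$, then a finite unramified cover of $X$ is a distal Ghys quotient.
\end{prop}

\begin{proof}
If $\kappa=0$, then $ds+u_\infty dx$ is a global closed holomorphic form, by Lemma~\ref{transverse}. Its kernel contains $L$. Together with $d\theta$ and $d\theta\wedge dy$, it defines a Salamon flag.

Suppose that $\kappa\neq0$. Let $\psi$ be a smooth radial bump function on $\C$ of integral one. Replace $u$ by the smooth 1-connection
$$\tilde u(p)=r^{-2}\int_{L_p}u(p+w)\,\psi(w/r).$$
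By Lemma~\ref{slope}, the restriction of $e^{-s}d\tilde u$ to $L$ tends uniformly to $\kappa\,dy$ as $r\to\infty$. Fix $r$ so large that it is a real isomorphism at every point.

Use the transverse projective structure to develop $x$ to a map $\Xt\to\mathbb{P}^1$. Consider the triples formed by a point of $\mathbb{P}^1$, a non-zero covector at that point, and a value of a 1-connection there. The group ${\rm PSL}(2,\C)$ acts simply transitively on them. Thus $(x,e^sdx,\tilde u)$ is a smooth local diffeomorphism $\Xt\to{\rm PSL}(2,\C)$. It is equivariant for a homomorphism $\Gamma\to{\rm PSL}(2,\C)\times{\rm U}(1)$, where ${\rm U}(1)$ rotates the covector. This product preserves a Riemannian metric, whose pull-back descends to $X$ and is therefore complete. So the map is a covering, and $\Xt$ is diffeomorphic to $\SL$.

It follows that the holomorphic map $(x,e^sdx)$ lifts to a fibre bundle $\Xt\to Y=\C^2\setminus\{0\}$. Its fibres are the leaves of $L$, and they are planes. Since $\partial_y$ is complete, this is a holomorphic principal $\C$-bundle. As in Case~1 of Proposition~\ref{trich}, we pass to a finite cover so that $\Gamma$ is a torsion-free cocompact lattice in $\SL$. It acts on $Y$ by $z\mapsto\nu(\gamma)\gamma z$ and multiplies $\partial_y$ by $\chi(\gamma)$, for unitary characters $\nu$ and $\chi$.

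The space $H^1(Y,\OO)$ consists of the Laurent series $\sum_{i,j\geq1}c_{ij}z_1^{-i}z_2^{-j}$ that converge on $(\C^*)^2$. Its part of degree $-k-2$ is the $\SL$-module ${\rm Sym}^k\C^2$. The group $\Gamma$ acts by scalars on the class of our bundle, and hence on each homogeneous component of this class. By Borel density, the components with $k\geq1$ vanish. The bundle $\SL\to Y$ given by the first column has an invariant class, which is non-zero because $\SL$ is Stein and $Y$ is not. So, after rescaling $y$, the bundle $\Xt$ is either $Y\times\C$ or $\SL$.

In the two cases we have the model actions
$$(z,y)\mapsto(\nu(\gamma)\gamma z,\ \chi(\gamma)y)\qquad\mbox{and}\qquad g\mapsto\gamma g\,{\rm diag}(\nu(\gamma),\nu(\gamma)^{-1}).$$
The second also multiplies $\partial_y$ by $\chi$, because this character is determined by the action on the non-zero class of the bundle. The deck action therefore differs from the model by translations along the fibres. These form a cocycle $f$ with values in $H^0(\Xt,\mathcal{S})$, which by Hartogs' theorem is $\OO(\C^2)$ with a unitary twist.

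The group $H^1(\Gamma,H^0(\Xt,\mathcal{S}))$ injects into $H^1(X,\mathcal{S})$, so it is finite-dimensional. Hence the coboundaries are closed in the Fr\'echet space of cocycles. By \eqref{rag}, each homogeneous component of $f$ of positive degree is a coboundary. Thus $f$ is cohomologous to its constant term, and after a change of trivialization we may assume that each $f_\gamma$ is constant.

If $\Xt=Y\times\C$, the second derived subgroup of $\Gamma$ now acts by $(z,y)\mapsto(\gamma z,y)$. It contains a loxodromic element, whose powers do not act properly on $Y$. This is impossible. So $\Xt=\SL$, and $\Gamma$ acts by $g\mapsto\gamma g\rho(\gamma)^{-1}$, with $\rho$ upper triangular and with unitary diagonal.
\end{proof}

\section{Classification and non-nilpotent complex structures}\label{classif}

\noindent We now combine the results of the previous sections.

\begin{thrm}\label{main}
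A compact connected complex threefold $X$ has numerically flat tangent bundle if and only if it has a finite unramified cover which is one of the following:
\begin{enumerate}
\item[(a)] a quotient of $\C^3$ by a polycyclic group of triangular automorphisms \eqref{tri};
\item[(b)] a distal Ghys quotient of $\SL$.
\end{enumerate}
In particular, its universal cover is biholomorphic to $\C^3$ or to $\SL$.
\end{thrm}

\begin{proof}
Necessity follows from Propositions~\ref{trich}, \ref{global} and~\ref{unif}. We have seen that the manifolds in (a) and (b) have numerically flat tangent bundle. Nefness descends along a finite unramified cover, by averaging metrics on the tautological line bundle over the sheets.
\end{proof}

For nilpotent fundamental groups no cover is needed.

\begin{thrm}\label{nil3}
For a compact connected complex threefold $X$ the following are equivalent:
\begin{enumerate}
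\item[(i)] $X$ is biholomorphic to a complex nilmanifold;
\item[(ii)] $T_X$ is nef, $K_X$ is trivial and $\pi_1(X)$ is nilpotent;
\item[(iii)] $T_X$ is numerically flat and $\pi_1(X)$ is nilpotent.
\end{enumerate}
\end{thrm}

\begin{proof}
Salamon's coframe gives (i)$\Rightarrow$(ii), and (ii)$\Rightarrow$(iii) is clear. Assume (iii). Case (b) of Theorem~\ref{main} is excluded, so $\Xt\cong\C^3$ and $\Gamma$ is torsion-free. Let $G\supset\Gamma$ be its Malcev completion. By Theorem~\ref{converse}, $\Xt$ is $G$ with a left-invariant complex structure, and a normal subgroup $\Gamma_0\subset\Gamma$ of finite index acts by left translations.

For $\gamma\in\Gamma$, let $\hat\gamma$ be the deck transformation and $L_\gamma$ the left translation. The biholomorphism $h_\gamma=L_\gamma^{-1}\hat\gamma$ commutes with $\Gamma_0$, so $g^{-1}h_\gamma(g)$ is bounded. By \cite{HRSTW} and \cite[Section~3]{HST}, there is a biholomorphism $G\to\C^3$ which, together with its inverse, is a real polynomial map in exponential coordinates. In these coordinates $h_\gamma$ is entire and has polynomial growth, so it is polynomial.

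The identity $h_\gamma L_g=L_gh_\gamma$ is polynomial in $g$ and holds on the Zariski dense subgroup $\Gamma_0$. So it holds on $G$, and $h_\gamma$ is a right translation. It follows that $\gamma\mapsto h_\gamma$ is a homomorphism from the finite group $\Gamma/\Gamma_0$ to a torsion-free group. Hence $\hat\gamma=L_\gamma$ for all $\gamma$.
\end{proof}

By \cite{UV}, the only six-dimensional nilpotent Lie algebras with non-nilpotent complex structures are $(0,0,0,12,23,14-35)$ and $(0,0,12,13,23,14+25)$. Up to equivalence their complex structures are $J_0^\pm$ and $J_1^\pm$, respectively. The same paper solves the Strominger system for $J_0^\pm$. Theorem~\ref{nil3} replaces the invariance hypothesis in these results by a condition on the tangent bundle.

\begin{cor}
Let $X$ be a compact complex threefold with numerically flat tangent bundle, and suppose that $\pi_1(X)$ is a lattice in the simply connected group of one of these two algebras. Then $X$ is a complex nilmanifold whose complex structure is equivalent to $J_0^\pm$ or to $J_1^\pm$, respectively. In the first case $X$ is balanced and carries the solutions of \cite{UV}, with constant dilaton and with the Chern connection in the anomaly cancellation condition.
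\end{cor}

\begin{rmrk}
{\rm It is asked in \cite{COP} whether a compact complex manifold with trivial canonical bundle and the homotopy type of a torus is a complex torus. That paper proves it for threefolds with a non-constant meromorphic function. Theorem~\ref{nil3} proves it for threefolds with nef tangent bundle, whatever their algebraic dimension.

The condition on $K_X$ cannot be dropped. Blanchard's structures on the six-torus, recalled in \cite{COP}, are fibred over an elliptic curve with globally generated vertical tangent bundle, so their tangent bundles are nef. Nor can ``nilpotent'' be weakened to ``polycyclic'', as Nakamura's parallelizable solvmanifolds \cite{N} show.}
\end{rmrk}

\end{document}
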